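# $\overline M_{0,N}/S_N$ and $\overline M_g$ are not Mori dream spaces, and $\overline M_{0,8}$ has a non-finitely generated section ring

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over an algebraically closed field $k$, of any characteristic unless stated otherwise.

### Known results

Hu and Keel [HK] asked whether $\overline M_{0,n}$ is a Mori dream space (MDS). It is one for $n\le6$. The negative answers are as follows.

| Range | Characteristic | Authors |
|---|---|---|
| $n\ge134$ | 0 | Castravet–Tevelev [CT15] |
| $n\ge13$ | 0 | González–Karu [GK] |
| $n\ge10$ | 0 | Hausen–Keicher–Laface [HKL] |
| $n\ge10$ | any | Castravet–Laface–Tevelev–Ugaglia [CLTU] |
| $n\ge8$ | 0 | Mullane [Mu25] |
| $n\ge7$ | any | Braun [Br] |

By Braun's theorem, the range of $n$ in the Castravet–Tevelev theorem cannot be improved further. We strengthen its conclusion.

### New results

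First, finite generation can fail for the section ring $R(D)=\bigoplus_{m\ge0}H^0(mD)$ of a single divisor. This is stronger than failure for the Cox ring. The proofs in [CT15, GK, HKL] give such a divisor for $n\ge10$ in characteristic $0$, because they rest on a nef and big divisor on a surface that is not semiample. The later theorems prove that the effective cone is not polyhedral, which does not by itself give such a divisor. We find the exact threshold.

**Theorem A.**

1. *In every characteristic there are an explicit big divisor $D$ and a boundary divisor $\delta$ on $\overline M_{0,8}$ such that*
$$\inf\{\operatorname{ord}_\delta(f)/m:\ m\ge1,\ 0\ne f\in H^0(mD)\}=\sqrt{483}-21.$$
*Hence, for every $n\ge8$, some line bundle on $\overline M_{0,n}$ has a non-finitely generated section ring.*
2. *In characteristic $0$ this is sharp: for $n\le7$, every line bundle on $\overline M_{0,n}$ has a finitely generated section ring.*

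Part 2 is a direct application of [BCHM]. The new content is part 1.

Second, the failure persists when the points are unordered.

**Theorem B.** *In every characteristic, $\overline M_{0,N}/S_N$ is not an MDS for $N\ge130$. For $N\ge258$ it carries a line bundle with non-finitely generated section ring.*

Normal $\mathbb Q$-factorial projective images of an MDS are MDSs [Ok]. So for $N\ge130$, no quotient of $\overline M_{0,N}$ by a subgroup of $S_N$ is an MDS. The case of the trivial subgroup contains the main theorem of [CT15]. Over $\mathbb C$, it also follows that the moduli space of stable hyperelliptic curves of genus $g\ge64$ is not an MDS. The effective cone of $\overline M_{0,N}/S_N$ is simplicial [KM], so it cannot detect this failure.

The proof of Theorem B studies divisors near one subvariety of the boundary. A similar idea removes the marked points altogether.

**Theorem C.** *In every characteristic, $\overline M_g$ is not an MDS for $g\ge6$.*

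In characteristic $0$, $\overline M_{g,n}$ was known not to be an MDS for $g\ge3,\ n\ge1$ [Ke99], for $g=1,\ n\ge3$ [CC], and for $g\ge2,\ n\ge2$ [Mu20]. To my knowledge, no $\overline M_{0,N}/S_N$ and no $\overline M_g$ was previously known not to be an MDS. The bounds $130$, $258$ and $6$ are not claimed to be optimal.

### Sources of ideas

The matrices in §3 are those of the hypertree construction of [CT13]. The tricanonical form on $\overline M_{0,7}$ and its discrepancy bound are used in [Br]. Section 5 adapts Cutkosky's projective bundle construction [Cu]. Attaching maps are used to compare symmetric and non-symmetric nef divisors in [FM]. Section 7 is in the spirit of [Ke99] and [GKM]. Our proofs do not use the results in the table.

## 2. Conventions

An MDS is a normal projective $\mathbb Q$-factorial variety $Y$ with $\operatorname{Pic}(Y)_{\mathbb Q}=N^1(Y)_{\mathbb Q}$ and finitely generated Cox ring [HK, Prop. 2.9]. We grade the Cox ring by a lattice of Cartier divisors.

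**Lemma 2.1.** *Let $Y$ be an MDS and $y$ a point of $Y$, not necessarily closed. The classes of effective $\mathbb Q$-divisors whose support misses $y$ form a finitely generated cone $\Sigma_y$. Only finitely many different cones $\Sigma_y$ occur.*

*Proof.* Choose finitely many homogeneous generators $f_i$ of the Cox ring. If a section is nonzero at $y$, so is some monomial in the $f_i$ of the same degree. Thus $\Sigma_y$ is generated by the degrees of those $f_i$ with $f_i(y)\neq0$. ∎

**Lemma 2.2.** *Let $R'$ be a finitely generated graded subalgebra of a section ring, with $R'\ne k$, and let $\delta$ be a prime divisor. The infimum of $\operatorname{ord}_\delta(f)/\deg f$ over nonzero homogeneous $f\in R'$ of positive degree is rational.*

*Proof.* It is attained at one of the homogeneous generators. ∎

We write $\delta_S=\delta_{S^c}$ for the boundary divisors of $\overline M_{0,n}$. They have simple normal crossings and generate the Picard group, which is free, of rank $42$ when $n=7$ [Ke92]. A *pseudo-isomorphism* is a birational map that is an isomorphism in codimension one.

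## 3. A pseudo-isomorphism attached to the Fano plane

Let $X=\overline M_{0,7}$. Write $B_{ij}=\delta_{\{i,j\}}$ and $B=\sum B_{ij}$, and write $D_T=\delta_T$ for the $35$ triples $T$.

### 3.1. A quadratic space

Take a general curve in $B_{ij}$ and let its node move along the component with five markings. This gives a curve $\beta_{ij}\subset B_{ij}$. In the same way, moving the node along the component with four markings gives a curve $\gamma_T\subset D_T$. These curves cover dense subsets of $B_{ij}$ and $D_T$, so each meets every other prime divisor nonnegatively.

The normal bundle of a boundary divisor is minus the sum of the two $\psi$-classes at the node. It follows that the only nonzero intersections with boundary divisors are
$$\beta_{ij}\cdot B_{ij}=-3,\qquad \beta_{ij}\cdot D_S=1\quad(i,j\in S),$$
$$\gamma_T\cdot D_T=-2,\qquad \gamma_T\cdot D_S=1\quad(S\cap T=\emptyset).$$

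In particular the $B_{ij}$ are linearly independent, and
$$V=\operatorname{Pic}(X)_{\mathbb R}/\langle B_{ij}\rangle$$
has dimension $21$. The matrix $(\gamma_T\cdot D_S)$ is symmetric, so $(D_T,x)=\gamma_T\cdot x$ defines an $S_7$-invariant symmetric bilinear form on $V$.

This matrix is the adjacency matrix of the Kneser graph $K(7,3)$ minus twice the identity. That graph has eigenvalues $4,-3,2,-1$ with multiplicities $1,6,14,14$ [GR, §9.4]. So the matrix has rank $21$, and the form on $V$ is nondegenerate.

Let $\mathcal C\subset V$ be the image of the cone of effective $\mathbb R$-divisors.

**Lemma 3.1.** *If $L\in\operatorname{Pic}(X)_{\mathbb R}$ has image in $\mathcal C$ and $\beta_{ij}\cdot L\le0$ for all $i,j$, then $L$ is effective.*

*Proof.* Write $L=L'+\sum c_{ij}B_{ij}$, where $L'$ is effective and contains no $B_{ij}$. Then $3c_{ij}=\beta_{ij}\cdot L'-\beta_{ij}\cdot L\ge0$. ∎

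### 3.2. The tricanonical form

The standard formula for the canonical class gives a boundary divisor of type $j\,|\,n-j$ the coefficient $j(n-j)/(n-1)-2$. Hence $3K_X\sim-B$. Let $\Omega$ be a rational tricanonical form with divisor $-B$. It is unique up to a scalar.

Let $E$ be an exceptional prime divisor over $X$, with centre of codimension $c\ge2$. Since $B$ has simple normal crossings, $E$ has log discrepancy at least $2c/3\ge4/3$ for the pair $(X,B/3)$; see [Ko, Cor. 2.11]. Thus $\operatorname{ord}_E\Omega\ge1$. For all divisorial valuations we therefore have
$$\operatorname{ord}_E\Omega\ \begin{cases}=-1&\text{if $E$ is a component of $B$,}\\ =0&\text{if $E$ is another prime divisor on $X$,}\\ \ge1&\text{if $E$ is exceptional over $X$.}\end{cases}\tag{1}$$

### 3.3. The map

Let $\Phi$ be the set of seven lines of a Fano plane on the seven labels. Call the other $28$ triples *triangles*. A triangle $T$ has three sides, and its *centre* is the unique point on none of them.

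Let $X'$ be the copy of $\overline M_{0,7}$ with markings indexed by $\Phi$. Primes denote objects on $X'$. For a triangle $T$, let $T'\subset\Phi$ be its set of sides. For a point $r$, let $r'\subset\Phi$ be the set of lines through $r$. The triples $r'$ are the lines of the dual plane $\Phi'$, and the triples $T'$ are its triangles.

A line is disjoint from four triangles and from no line. A triangle is disjoint from one line and three triangles. So the class
$$v_\Phi=\tfrac16\Big(\sum_{T\notin\Phi}D_T-\sum_{T\in\Phi}D_T\Big)\in V$$
satisfies
$$(v_\Phi,D_T)=\begin{cases}1&T\in\Phi,\\0&T\notin\Phi,\end{cases}\qquad (v_\Phi,v_\Phi)=-\tfrac76.\tag{2}$$

**Proposition 3.2.** *There is a pseudo-isomorphism $\tau:X\dashrightarrow X'$ taking $B$ to $B'$, and taking $D_T$ to $D'_{T'}$ for every triangle $T$. It induces an isometry $V\to V'$ with $v_\Phi\mapsto-v_{\Phi'}$.*

*Proof.* **Step 1: construction.** Represent a point of $M_{0,7}$ by vectors $x_p\in k^2$, and put $[pq]=\det(x_p,x_q)$. Each line $\{a,b,c\}\in\Phi$ gives a relation
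$$[bc]x_a+[ca]x_b+[ab]x_c=0,$$
unique up to a scalar. These relations are the rows of a $7\times7$ matrix $\mathsf M$ of rank at most $5$. Its nonzero entries are exactly at the incidences of the plane.

Suppose $\mathsf M$ has rank $5$. A basis of its left kernel gives vectors $y_\ell\in k^2$ for $\ell\in\Phi$. Since $\bigwedge^5\mathsf M$ has rank one, the minor omitting rows $\ell,m$ and columns $p,q$ equals $\pm\kappa\det(y_\ell,y_m)[pq]$, with $\kappa\ne0$ independent of the indices.

Let $\ell=\{r,a,b\}$, $m=\{r,c,d\}$ and $\{r,p,q\}$ be the lines through $r$. We may name the points so that the other lines are $pac,pbd,qad,qbc$. Expanding along column $r$, the minor omitting rows $\ell,m$ and columns $p,q$ is
$$\pm[pq]\big([pa][pb][qc][qd]-[pc][pd][qa][qb]\big)=\pm[pq]^2F_r.$$
Here $F_r$ is the determinant of $x_px_q,\ x_ax_b,\ x_cx_d\in\operatorname{Sym}^2k^2$. The identity is checked by taking $x_p,x_q$ as a basis.

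In an affine coordinate with $x_p=0$ and $x_q=\infty$, we have $F_r=\pm(x_ax_b-x_cx_d)$. No bracket divides $F_r$, so $F_r$ is irreducible. Let $K_r\subset X$ be the closure of $\{F_r=0\}$, a Keel–Vermeire divisor.

On $U=M_{0,7}\setminus\bigcup K_r$ the matrix has rank $5$. Up to a common nonzero factor,
$$\det(y_\ell,y_m)=\pm[pq]F_r,\qquad r=\ell\cap m,\quad \{p,q\}=(\ell\cup m)^c.\tag{3}$$
Thus $U$ parametrizes, up to scaling rows and columns, the rank $5$ matrices with this incidence pattern and with all $5\times5$ minors nonzero. This description is invariant under transposition. Hence $x\mapsto y$ is an isomorphism $\tau:U\to U'$, whose inverse is the same construction for $\Phi'$. It commutes with $\operatorname{Aut}(\Phi)$.

**Step 2: orders of vanishing.** Call the three pairs $\{a,b\},\{c,d\},\{p,q\}$ the *$r$-pairs*. An *$r$-transversal* is a triple meeting all three. The $r$-transversals are the four lines missing $r$ and the four triangles with centre $r$.

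For $|S|=2,3$, orders along $\delta_S$ are computed by substituting $x_i=x+\varepsilon z_i$ for $i\in S$, with all other data general. In $\varepsilon$, the bracket $[pq]$ has order $1$ if $p,q\in S$, and order $0$ otherwise. By its affine formula, $F_r$ has order $1$ if $S$ is an $r$-transversal, and order $0$ otherwise.

So the right side of (3) has the following orders.

* Along $K_r$: order $1$ if $\ell,m\in r'$, and order $0$ otherwise.
* Along $D_T$, for a triangle $T$: order $1$ if $\ell,m\notin T'$, and order $0$ otherwise.

For the second case, note that the lines outside $T'$ are the line disjoint from $T$ and the three lines through its centre. The three pairs containing the first line get their zero from the bracket. The other three pairs get theirs from $F_r$.

The orders of all cross-ratios determine the dual graph of a stable limit. Hence $\tau$ sends the generic point of $K_r$ into the open stratum of $D'_{r'}$, and the generic point of $D_T$ into the open stratum of $D'_{T'}$.

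**Step 3: no divisor is contracted.** The function $\tau^*\Omega'/\Omega$ is a unit on $U$. By unique factorization, it is a constant times a Laurent monomial in the brackets and the $F_r$, of degree zero in each $x_p$. It is preserved up to scalars by $\operatorname{Aut}(\Phi)$, which is transitive on points and on pairs. Both $\prod F_r$ and $\prod[pq]$ have degree $6$ in each $x_p$. Therefore
$$\tau^*\Omega'=\text{const}\cdot\Big(\prod_rF_r\Big/\prod_{p<q}[pq]\Big)^e\,\Omega$$
for an integer $e$.

The order of this form along $B_{pq}$ is $-1-e$. By (1) for $X'$, we get $e\le0$. Its order along $K_r$ is $e$. Since $\Omega'$ is regular along the open stratum of $D'_{r'}$, we get $e\ge0$.

Thus $e=0$. By (1), $X$ and $X'$ have the same prime divisors, regarded as valuations, and $B$ corresponds to $B'$. Step 2 now gives $\tau(D_T)=D'_{T'}$ and $\tau(K_r)=D'_{r'}$.

**Step 4: the isometry.** The divisor of $F_r/([ab][cd][pq])$ shows that, in $V$,
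$$K_r=\sum_{T\text{ contains an $r$-pair}}D_T\ -\sum_{T\text{ an $r$-transversal}}D_T.\tag{4}$$
Up to permutations preserving the set of $r$-pairs, there are four types of triple: $rpq$, $rpa$, $pqa$, $pac$. Pairing them with (4) gives $-2+4$, $2-2$, $-2+2$, $2-1$ respectively. So
$$(K_r,D_T)=\begin{cases}2&\text{if $T$ is a line through $r$,}\\1&\text{if $T$ is an $r$-transversal,}\\0&\text{otherwise.}\end{cases}\tag{5}$$

The $28$ triangle divisors and the seven $K_r$ map to the $35$ generators of $V'$. We compare Gram matrices.

* The sides of a triangle disjoint from $T$ are the line disjoint from $T$ and two lines through the centre of $T$. So disjoint triangles have disjoint sets of sides. The converse follows by duality.
* For a triangle $T$, (5) gives $(K_r,D_T)=1$ if $r'\cap T'=\emptyset$, and $0$ otherwise.
* By (4) and (5), $(K_r,K_r)=6-8=-2$.
* For $s\ne r$, expand $K_s$ by (4) and pair with $K_r$. The lines through $s$ contribute $4$, and the other lines contribute $-6$. The four triangles with centre $r$ have $12$ sides in all, whose third points are equally distributed among the six points other than $r$. These triangles therefore contribute $2$, and $(K_r,K_s)=0$.

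These are the pairings of the images, so $\tau$ induces an isometry.

Finally, (2) and (4) give $(v_\Phi,K_r)=3-4=-1$, and $v_\Phi$ is orthogonal to the triangles. By nondegeneracy, its image is $-v_{\Phi'}$. ∎

## 4. An irrational threshold on $\overline M_{0,7}$

Label the points by $\mathbb Z/7$. Consider the two Fano planes
$$\Phi_+=\{i+\{1,2,4\}\}=\{124,235,346,045,156,026,013\},$$
$$\Phi_-=\{i+\{3,5,6\}\}=\{356,046,015,126,023,134,245\}.$$
The other $21$ triples are the *progressions* $\{j-d,j,j+d\}$, with $d\in\{1,2,4\}$. Let $Z_+$, $Z_-$, $Z_0$ be the sums of the $D_T$ over $\Phi_+$, over $\Phi_-$, and over the progressions. In $V$, put
$$v=v_{\Phi_+}=\tfrac16(Z_0+Z_--Z_+),\qquad \xi_1=v_{\Phi_+}+v_{\Phi_-}=\tfrac13Z_0.$$

The maps $i\mapsto di+j$, for $d\in\{1,2,4\}$, preserve both planes and act transitively on the progressions. The triples disjoint from $\{-1,0,1\}$ are $234$, $345$, $235\in\Phi_+$ and $245\in\Phi_-$. This has two consequences.

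First, the progressions form three mutually orthogonal $7$-cycles, one for each $d$. The sum over one cycle pairs to $0$ with every progression and to $1$ with every line of $\Phi_\pm$. By (2) and nondegeneracy,
$$\xi_1=\sum_jD_{\{j-d,j,j+d\}}\quad\text{for each }d,\qquad(\xi_1,\xi_1)=(\xi_1,v)=0.\tag{6}$$

Second, the Gram matrix of the progressions has rank $18$, and the radical of their span contains $\xi_1\ne0$. So they span the whole $19$-dimensional space $\langle v,\xi_1\rangle^\perp$.

### 4.1. Two pseudo-automorphisms

Apply Proposition 3.2 to $\Phi_+$, and give the line $i+\{1,2,4\}$ the label $i$. The dual plane becomes $\Phi_-$, and $\tau$ becomes a pseudo-automorphism $t$ of $X$.

The sides of $\{-1,0,1\}$ have labels $-3,-2,-1$. By equivariance, $t$ shifts each progression of difference $d$ by $-2d$. Hence
$$t\xi_1=\xi_1,\qquad tv=-v_{\Phi_-}=v-\xi_1.$$
So $g_1=t^7$ fixes $\langle v,\xi_1\rangle^\perp$ pointwise, and $g_1v=v-7\xi_1$.

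The permutation $\rho=(03)(56)$ preserves $\Phi_+$. Put $\xi_2=\rho\xi_1$ and $g_2=\rho g_1\rho$. Taking $d=2$ in (6),
$$\xi_1=D_{246}+D_{136}+\big(D_{024}+D_{146}+D_{135}+D_{035}+D_{025}\big),$$
$$\xi_2=D_{245}+D_{015}+\big(D_{234}+D_{145}+D_{016}+D_{036}+D_{236}\big).$$
Let $Q$ be the sum of the ten divisors in parentheses, and put
$$M=D_{246}+D_{136}+D_{245}+D_{015}.$$
In the expression for $\xi_2$, the triples $245$ and $015$ belong to $\Phi_-$, and the other five are progressions. Therefore $(\xi_1,\xi_2)=2$. Using also the symmetry $\rho$, we see that $Q$ is orthogonal to $W=\langle v,\xi_1,\xi_2\rangle$.

The isometry $g_1$ fixes $W^\perp$, so it preserves $W$. The conditions
$$(g_1\xi_2,\xi_1)=2,\qquad(g_1\xi_2,v-7\xi_1)=0,\qquad(g_1\xi_2,g_1\xi_2)=0$$
force $g_1\xi_2=\xi_2-12v+42\xi_1$. The formulas for $g_2$ follow by exchanging the indices $1$ and $2$.

Consider the isotropic vectors
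$$\eta(x,y)=42x^2\xi_1-12xy\,v+y^2\xi_2.$$
Substitution gives $g_1\eta(x,y)=\eta(x+y,y)$ and $g_2\eta(x,y)=\eta(x,y+42x)$. Thus $g=g_1g_2$ satisfies
$$g\,\eta(x,y)=\eta(43x+y,\ 42x+y).$$

Let $z_\pm=(21\pm\sqrt{483})/42$ be the roots of $42z^2=42z+1$. Put
$$\xi=\xi_1+\xi_2,\qquad w=42\xi_1-12v,\qquad\theta_\pm=\eta(z_\pm,1)=\xi+z_\pm w.$$
Then $g\theta_\pm=(22\pm\sqrt{483})^2\,\theta_\pm$.

### 4.2. The threshold

Define an integral divisor on $X$ and a real number by
$$A=12Z_0+2Z_+-2Z_-+Q+14B,\qquad s_0=1/z_+=\sqrt{483}-21\in(0,1).$$

**Proposition 4.1.** *Let $0\le s\le1$. Then $A+sM$ is big if $s>s_0$, and is not pseudoeffective if $s<s_0$.*

*Proof.* In $V$ we have $w=12Z_0+2Z_+-2Z_-$ and $\xi=M+Q$. So the image of $A+sM$ is
$$w+s\xi+(1-s)Q.$$

The class $\xi_1$ lies in $\mathcal C$. It pairs nonnegatively with boundary divisors by (2), and with all other prime divisors by (6). So $\xi$ lies in both $\mathcal C$ and its dual cone $\mathcal C^\vee$. The same holds for every $g^m\xi$, $m\in\mathbb Z$, because $g$ is an isometry induced by a pseudo-automorphism.

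Since $z_-<0<z_+$, the class $\xi$ is a positive combination of $\theta_+$ and $\theta_-$. The rays through $g^m\xi$ therefore tend to those through $\theta_\pm$ as $m\to\pm\infty$. Hence
$$\mathbb R_{>0}\theta_++\mathbb R_{>0}\theta_-\subset\mathcal C,\qquad\theta_+\in\mathcal C^\vee.\tag{7}$$

We have $w+s_0\xi=s_0\theta_+$ and $(\theta_+,\theta_+)=(\theta_+,Q)=0$. So
$$(\theta_+,A+sM)=(s-s_0)(\theta_+,\xi)=(s-s_0)(2+84z_+^2).$$
This is negative for $s<s_0$, which proves the second assertion.

Now let $s>s'>s_0$, and write $w+s\xi=(w+s'\xi)+(s-s')\xi$. By (7), the first summand stays in $\mathcal C$ under small perturbations in $\langle\xi,w\rangle$. The second is a positive combination of all the progressions and their images under $\rho$. These span
$$\langle v,\xi_1\rangle^\perp+\langle v,\xi_2\rangle^\perp=v^\perp,$$
so the second summand stays in $\mathcal C$ under small perturbations in $v^\perp$. Since $(w,v)=14\ne0$, the image of $A+sM$ is in the interior of $\mathcal C$.

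Each pair $\{i,j\}$ lies in one line of each plane $\Phi_\pm$ and in three progressions, at most two of which have the same difference. Hence
$$\beta_{ij}\cdot(A+sM)\le36+2-2+4-42<0.$$
By Lemma 3.1, all classes near $A+sM$ are effective. So $A+sM$ is big. ∎

In particular, the effective cone of $\overline M_{0,7}$ is not rational polyhedral. This recovers Braun's result that $\overline M_{0,7}$ is not an MDS. Theorem A also needs the special form of the direction $M$.

## 5. Proof of Theorem A

Let $\pi:\overline M_{0,8}\to X$ be the universal curve, with eighth marking $*$. We have
$$M=\sum_{S\in\mathcal S}\delta_S,\qquad\mathcal S=\{0135,\ 136,\ 0136,\ 015\}.$$
Every $S\in\mathcal S$ contains $1$ and contains neither $2$ nor $4$.

Let $u:\overline M_{0,8}\to\overline M_{0,4}=\mathbb P^1$ be the cross-ratio that equals $0,\infty,1$ when $*$ meets the markings $1,2,4$ respectively. It has degree one on each fibre of $\pi$, and $k(\overline M_{0,8})=k(X)(u)$. Write $(u)_0$ and $(u)_\infty$ for its divisors of zeros and poles. On $\overline M_{0,8}$,
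$$\pi^*M=\sum_{S\in\mathcal S}(\delta_S+\delta_{S\cup*}),\qquad(u)_0\ge\sum_{S\in\mathcal S}\delta_{S\cup*}.\tag{8}$$
Define
$$D=\pi^*A+(u)_\infty+\sum_{S\in\mathcal S}\delta_S.$$

**Lemma 5.1.** *As spaces of rational functions,*
$$H^0(\overline M_{0,8},mD)=\bigoplus_{j=0}^mH^0(X,mA+jM)\,u^j.$$

*Proof.* If $f\in H^0(mA+jM)$ and $0\le j\le m$, then (8) gives
$$\operatorname{div}(fu^j)+mD\ \ge\ -j\pi^*M+j(u)_0+(m-j)(u)_\infty+m\sum_{S\in\mathcal S}\delta_S\ \ge\ 0.$$

Conversely, a section of $mD$, restricted to the generic fibre of $\pi$, is a polynomial $\sum_{j=0}^mf_ju^j$ with $f_j\in k(X)$. Let $E\subset X$ be a prime divisor. We choose a component $E'$ of the reduced divisor $\pi^*E$ as follows.

* If $E$ is not a component of $M$, take the component on whose general fibre $u$ is nonconstant.
* If $E=\delta_S$ with $S\in\mathcal S$, take $E'=\delta_{S\cup*}$. Pick $i\in S\setminus\{1\}$, and define $u'$ like $u$, with $i$ in place of $4$. Then $u=\varphi u'$, where $\varphi\in k(X)$ is a cross-ratio with a simple zero along $E$. The function $u'$ is nonconstant on the general fibre of $E'\to E$.

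The restriction to $E'$ of $u$, respectively $u'$, is transcendental over $k(E)$. So leading terms cannot cancel, and in both cases
$$\operatorname{ord}_{E'}\Big(\sum_jf_ju^j\Big)=\min_j\big(\operatorname{ord}_Ef_j+j\operatorname{mult}_EM\big).$$
Also $\operatorname{mult}_{E'}D=\operatorname{mult}_EA$. Since $E$ was arbitrary, $\operatorname{div}f_j+mA+jM\ge0$ whenever $f_j\ne0$. ∎

*Proof of part 1.* Take $\delta=\delta_{\{1,*\}}$, which is not in the support of $D$. The order of the section $\sum f_ju^j$ along $\delta$ is the least $j$ with $f_j\ne0$. By Proposition 4.1, the ratios $j/m$ for which the summand in Lemma 5.1 is nonzero are exactly the rational numbers in $(s_0,1]$. So the infimum in the theorem is $s_0$. By Lemma 2.2, $R(D)$ is not finitely generated.

The divisor $A+M$ is big, and for suitable $m$ a summand with $j<m$ is also nonzero. So ratios of sections of $mD$ generate a field of transcendence degree $5$, and $D$ is big.

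For $n>8$, the pullback of $D$ under a forgetful map has the same section ring.

*Proof of part 2.* By pulling back, we may assume $n=7$. If no positive multiple of $L$ has a section, then $R(L)=k$. Otherwise $L\sim_{\mathbb Q}L'\ge0$. For small rational $\varepsilon>0$, the pair $(X,B/3+\varepsilon L')$ is klt, and its log canonical divisor is $\mathbb Q$-linearly equivalent to $\varepsilon L$.

In characteristic $0$, the log canonical ring of a projective klt pair with rational boundary is finitely generated [BCHM, Cor. 1.1.2]. So a Veronese subring of the domain $R(L)$ is finitely generated, and hence so is $R(L)$. ∎

## 6. Proof of Theorem B

Let $n=7$ and $N\ge130$, or let $n=8$ and $N\ge258$. Partition the $N$ labels into blocks $P_1,\dots,P_n$, where the sizes of $P_1,\dots,P_{n-1}$ are the first $n-1$ terms of
$$2,\ 3,\ 4,\ 8,\ 16,\ 32,\ 64.$$
These sizes add up to $65$ or $129$, which is at most $N/2$.

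For nonempty $I\subset\{1,\dots,n-1\}$, put $P_I=\bigcup_{i\in I}P_i$. The subset sums of $\{2,3,4\}$ are distinct modulo $8$. So the numbers $|P_I|$ are pairwise distinct and at most $N/2$. The $n$ block sizes are also distinct.

Let $Z=\overline M_{0,n}$. Define $\iota:Z\to\overline M_{0,N}$ by attaching, at the $i$-th marking, a fixed smooth rational tail carrying the labels $P_i$. Let $r:\overline M_{0,N}\to Z$ forget all labels except one from each block. Then $r\iota=\mathrm{id}$.

Call $\delta_S$ *bad* if $S$ is not a union of blocks. Bad divisors are disjoint from $\iota(Z)$. The remaining boundary divisors are the $\delta_{P_I}$.

**Proposition 6.1.** *Put $h=\prod_i|P_i|!$. For every divisor $L$ on $Z$ there is an $S_N$-invariant divisor $\widetilde L$ on $\overline M_{0,N}$, with $\iota^*\mathcal O(\widetilde L)\cong\mathcal O(L)$, such that the following holds. For every $j\ge1$ and $f\in H^0(Z,jL)$, the section $f^h$ is the restriction of an $S_N$-invariant section of $jh\widetilde L$.*

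*Proof.* We may assume that $L$ is a combination of boundary divisors $\delta_I$ with $n\notin I$. Modulo bad divisors, $r^*\delta_I$ equals $\delta_{P_I}$. By the choice of block sizes, so does the sum of all boundary divisors of type $|P_I|\,\big|\,N-|P_I|$. Hence there is an invariant divisor $L_1$ such that $L_1-r^*L$ is supported on bad divisors.

Next, recall the relation
$$\psi_a+\psi_b\sim\sum_{a\in S,\ b\notin S}\delta_S.$$
Choose a permutation $c$ whose cycles are the blocks, and sum this relation over all pairs $(a,c(a))$. We obtain an effective divisor $G\sim2\sum\psi_a$ whose components are exactly the bad divisors. The class of $G$ is invariant. So the invariant divisor $H=\sum_{\sigma\in S_N}\sigma^*G$ is linearly equivalent to $N!\,G$.

Put $\widetilde L=L_1+mH$ with $m$ large. Then
$$\widetilde L\sim r^*L+G_1,$$
where $G_1$ is effective and its components are exactly the bad divisors. In particular $\iota^*\mathcal O(\widetilde L)\cong\mathcal O(L)$.

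Given $f\neq0$, let $\tilde f\in H^0(j\widetilde L)$ be the product of $r^*f$ and the section defining $jG_1$. For $\sigma\in S_N$ there are two cases.

* Suppose $\sigma$ preserves every block. Then $\sigma\iota(Z)$ misses the bad divisors and $r\sigma\iota=\mathrm{id}$. So $\iota^*\sigma^*\tilde f$ has the same zero divisor as $f$, and is a nonzero constant multiple of $f$.
* Suppose it does not. The block sizes are distinct, so $\sigma$ does not permute the blocks. Hence some $\sigma(P_i)$ is not a union of blocks. Then $\sigma\iota(Z)$ lies in the bad divisor $\delta_{\sigma(P_i)}$, and $\iota^*\sigma^*\tilde f=0$.

The first case occurs for exactly $h$ permutations. The $h$-th elementary symmetric function of the $N!$ sections $\sigma^*\tilde f$ is therefore an invariant section that restricts to a nonzero multiple of $f^h$. ∎

Let $q:\overline M_{0,N}\to Y=\overline M_{0,N}/S_N$ be the quotient map. The variety $Y$ is normal, projective and $\mathbb Q$-factorial. Every invariant divisor is the pullback of a $\mathbb Q$-divisor on $Y$.

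*The case $N\ge130$.* Take $n=7$, and suppose that $Y$ is an MDS. Let $y$ be the generic point of $q\iota(Z)$. The cone $\Sigma_y$ of Lemma 2.1 is finitely generated. Its pullback to $Z$ consists of effective classes, and by Proposition 6.1 it contains every effective rational class. So the effective cone of $\overline M_{0,7}$ is rational polyhedral. This contradicts Proposition 4.1.

*The case $N\ge258$.* Take $n=8$, and let $L=D$ be the divisor of §5. Choose $e>0$ with $e\widetilde L=q^*L_Y$ for a Cartier divisor $L_Y$ on $Y$. Sections of multiples of $L_Y$ are the invariant sections of the corresponding multiples of $e\widetilde L$.

Let $R'$ be the image of $R(L_Y)$ in $R(D)$. It contains $f^{he}$ for every homogeneous $f\in R(D)$. So the infimum of $\operatorname{ord}_\delta/\deg$ on $R'$ is again $\sqrt{483}-21$. By Lemma 2.2, $R'$ is not finitely generated, and neither is $R(L_Y)$. ∎

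## 7. Proof of Theorem C

**Lemma 7.1.** *Let $Y$ be an MDS, $U\subset Y$ an open set, and $f:U\to W$ a proper morphism of varieties. Let $F$ be a connected component of a closed fibre of $f$. If a $\mathbb Q$-divisor $L$ on $Y$ is nef on $F$, then a positive multiple of $L$ is globally generated on an open neighbourhood of $F$.*

*Proof.* By Stein factorization, we may assume that $F$ is a fibre. Let $\Lambda\subset\operatorname{Pic}(Y)_{\mathbb Q}$ be the subspace spanned by prime divisors disjoint from $F$. By Lemma 2.1, the cone
$$\Sigma=\Lambda+\bigcap_{y\in F}\Sigma_y$$
is rational polyhedral, hence closed. The intersection consists of the classes whose stable base locus misses $F$. So every class in $\Sigma$ has a multiple that is globally generated near $F$.

Suppose first that $L|_F$ is ample. Then $L$ is $f$-ample over a neighbourhood of $f(F)$ [EGA, 4.7.1]. So some $mL$ is generated by finitely many sections over an open set $U_1\supset F$. Since $Y$ is normal and $\mathbb Q$-factorial, these extend to global sections of $mL+E$, for an effective Cartier divisor $E$ supported outside $U_1$. Hence $L\in\Sigma$.

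If $L|_F$ is only nef, add a small ample class and use that $\Sigma$ is closed. ∎

Let $g\ge6$, and suppose that $\overline M_g$ is an MDS. In every characteristic, $\operatorname{Pic}(\overline M_g)_{\mathbb Q}$ is generated by $\lambda$ and the boundary classes $\delta_i$; see [ACG] and [Mo]. So the Cox ring commutes with extension of the algebraically closed ground field, and we may assume that $k$ is uncountable. We apply Lemma 7.1 twice.

**Step 1: a Torelli fibre.** Fix smooth curves $E,C,C'$ of genera $1,2,g-3$. The Torelli morphism $j:M_g^{\mathrm{ct}}\to A_g$, defined on the open set of curves of compact type, is proper. Let $T$ be its fibre over $E\times JC\times JC'$.

By Torelli's theorem and unique decomposition of principally polarized abelian varieties, $T$ consists of the curves of compact type whose components of positive genus are $E,C,C'$. Such a curve is a chain of these three, or a rational curve with these three attached as tails. So $T$ is the union of the images of three families:

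* $T_1=\{(p,x,x')\in C\times C\times C'\}$: glue $x$ to $x'$, and attach $E$ at $p$.
* $T_2=\{(p,x,x')\in C'\times C\times C'\}$: the same, with $p\in C'$.
* $T_3=\{(e,x,x')\in E\times C\times C'\}$: glue $x$ to $0\in E$ and $x'$ to $e$.

Let $\Delta$ denote the divisor $p=x$, $p=x'$ or $e=0$ respectively. Over $\Delta$ a rational component appears. Write $K_p,K_x,K_{x'}$ for the pullbacks of the canonical classes of the corresponding factors.

Since $g\ge6$, the nodes that separate $E$, $C$ and $C'$ from the rest of the curve have the three different types $1,2,3$. We use the standard clutching formulas [ACG, Ch. XIII and XVII]. A permanent node contributes minus its two $\psi$-classes to the corresponding $\delta_i$, and the new node contributes $\Delta$. On the middle component, each $\psi$-class is the canonical class plus $\Delta$. This gives the following pullbacks.

| | $\delta_1$ | $\delta_2$ | $\delta_3$ |
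|---|---|---|---|
| $T_1$ | $-K_p-\Delta$ | $\Delta$ | $-K_x-K_{x'}-\Delta$ |
| $T_2$ | $-K_p-\Delta$ | $-K_x-K_{x'}-\Delta$ | $\Delta$ |
| $T_3$ | $\Delta$ | $-K_x-\Delta$ | $-K_{x'}-\Delta$ |

Put $L=-\delta_2-\delta_3$. It pulls back to $K_x+K_{x'}$ on $T_1$ and $T_2$, and to the ample class $K_x+K_{x'}+2\Delta$ on $T_3$. So $L$ is nef on $T$. The curves in $T$ of $L$-degree zero are exactly the images of the curves in $T_1$ or $T_2$ along which $x$ and $x'$ are constant.

**Step 2: a smaller fibre.** By Lemma 7.1, a multiple of $L$ defines a morphism $\phi:U\to\mathbb P^m$ on a neighbourhood $U$ of $T$. Since $j$ is proper, we may take $U=j^{-1}(W)$ with $W\subset A_g$ open. Then $(j,\phi):U\to W\times\mathbb P^m$ is proper.

For $(x,x')\in C\times C'$, let $F_{x,x'}\subset T$ be the connected curve obtained by attaching $E$ at a varying point of the nodal curve $C\cup_{x\sim x'}C'$. Any point of $F_{x,x'}$ determines this nodal curve, by removing $E$ and stabilizing. So two of the sets $F_{x,x'}$ are equal or disjoint.

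By Step 1, the components of the $F_{x,x'}$ are exactly the curves in $T$ contracted by $\phi$. A connected projective set is connected by chains of curves. Hence each $F_{x,x'}$ is a connected component of a fibre of $(j,\phi)$.

**Step 3: the contradiction.** Put $L'=-\delta_1-3\delta_2$. By the table, its pullbacks to the two curves covering $F_{x,x'}$ are
$$K_C-2x\quad\text{on }C,\qquad K_{C'}+4x'\quad\text{on }C'.$$
The first has degree $0$ and the second has positive degree. So $L'$ is nef on $F_{x,x'}$.

By Lemma 7.1, a positive multiple of $K_C-2x$ is globally generated, hence trivial. This holds for every $x\in C$. But $x\mapsto K_C-2x$ is a nonconstant morphism $C\to JC$, so its image is uncountable, while $JC$ has only countably many torsion points. This contradiction proves Theorem C. ∎
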